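\documentclass[12pt]{extarticle}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pole}{pole}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

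\title{\bf From $\mathbf{G_2}$ to Genus Nineteen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We prove that the moduli space of curves of genus $19$ is of general type.
General type was previously known only in genus at least $22$.
Linear sections of the $G_2$-Grassmannian are curves of genus $10$ with a rank two
bundle that has canonical determinant and seven sections.
We study the next divisor of this kind, given by ten sections in genus $19$.
Its slope is $845/132$. Transversality comes from degenerating contact curves
in orthogonal Grassmannians. The class is computed on nodal and cuspidal curves.
\end{abstract}

\section{Introduction}

The $G_2$-Grassmannian is a five-dimensional variety of lines on a quadric in
$\mathbb{P}^6$. Joswig, Kuehn, Sturmfels and Vall\'ee \cite{JKSV} determined its
tropicalization. They were motivated by its linear sections of codimension four.
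These are canonical curves of genus $10$, and by Mukai's theory they fill the divisor
$\mathcal{K}\subset\M_{10}$ of curves on K3 surfaces. The tautological bundle equips
each such curve $C$ with a rank two bundle $E$ that satisfies
\begin{equation}\label{eq:mukai}
 \det E\,\cong\,\omega_C\qquad\text{and}\qquad h^0(E)\,\geq\,k,
\end{equation}
where $k=7$. Stable bundles with canonical determinant depend on $3g-3$ parameters,
and having $k$ sections is expected to impose $\binom{k+1}{2}$ conditions \cite{BF,Muk}.
Hence (\ref{eq:mukai}) should define a divisor in $\M_g$ whenever
$\binom{k+1}{2}=3g-2$. The solution after $(k,g)=(7,10)$ is $(k,g)=(10,19)$.
That case is our topic. We work over $\CC$.

Such divisors matter because of the Kodaira dimension of $\Mbar_g$. An effective divisor
of class $a\lambda-b_0\delta_0-\cdots$ with $a/b_0<13/2$, and with large enough higher
coefficients, shows that $\Mbar_g$ is of general type. Harris, Mumford and Eisenbud
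\cite{HM,EH87} proved general type for $g\geq 24$. Farkas, Jensen and Payne \cite{FJP22}
added $g=22,23$ by tropical methods. In the other direction, $\Mbar_g$ is uniruled for
$g\leq 16$, the last case being due to Farkas and Verra \cite{FV}. This left the range
$17\leq g\leq 21$ open. Bakker and Grushevsky \cite{BG} showed that the smallest slope
tends to zero as $g\to\infty$, but that asymptotic result does not decide these genera.

Rank two bundles are a known source of small slopes. Farkas and Popa \cite{FP} disproved
the Slope Conjecture with $\mathcal{K}$, whose class is $7\lambda-\delta_0-\cdots$.
Other non-abelian Brill--Noether divisors were used in genus $13$ by \cite{FJP13} and in
genus $16$ by \cite{FV}. We show that the successor of $\mathcal{K}$ in genus $19$ has class
\[
 845\,\lambda\,-\,132\,\delta_0\,-\,\cdots,\qquad\text{where}\quad
 \frac{845}{132}\,=\,6.4015\ldots\,<\,\frac{13}{2}.
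\]
\emph{Consequently, $\Mbar_{19}$ is of general type.} The genera $17,18,20,21$ remain open.

The paper is organized as follows. Section~\ref{sec2} states our main results,
Theorems~\ref{thm:class} and~\ref{thm:general}, and it constructs the divisor as a
virtual class. To see that this class is effective, one must know that infinite families
of bundles (\ref{eq:mukai}) occur only in codimension two or more. This is
Theorem~\ref{thm:transversal}. Teixidor i Bigas \cite{Te08} proved a Petri theorem for
these bundles on the general curve. We need a statement on every divisor of $\M_{19}$,
and our argument does not use hers. It rests on a feature of the $G_2$-Grassmannian that
persists in genus $19$: the lines lie on a quadric. Section~\ref{sec3} studies the
resulting curves in orthogonal Grassmannians. Section~\ref{sec4} degenerates them, in the
spirit of \cite{EH83,We}.

Section~\ref{sec5} restricts the virtual class to curves with a node or a cusp.
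As in Lange, Newstead and Park \cite{LNP}, we integrate over the Hecke correspondence
with Thaddeus' formula \cite{Th}. Section~\ref{sec6} reduces the resulting residues to
the integers in Table~\ref{tab}. These come from one Schur polynomial.
Appendix~\ref{app} explains how they were computed and checked.

\section{A Divisor in Genus Nineteen}\label{sec2}

\begin{theorem}\label{thm:class}
A general curve of genus $19$ has no stable rank two bundle with canonical determinant and
ten independent sections. The closure of the locus of curves that have such a bundle
supports an effective divisor $\overline\cD$ on $\Mbar_{19}$, without boundary components,
of class $\,845\lambda-132\delta_0-\sum_{i=1}^9b_i\delta_i$.
\end{theorem}

\begin{theorem}\label{thm:general}
The moduli space $\Mbar_{19}$ is of general type.
\end{theorem}

\begin{proof}
If $a\lambda-\sum b_i\delta_i$ is the class of an effective divisor without boundary
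components, then $b_1\geq 12b_0-a$ and $b_i\geq(6i+18)b_0-(i+1)a$ for $2\leq i\leq 9$,
by \cite{FP}. For $\overline\cD$, this gives $b_1\geq 739$ and $b_i\geq 1531-53i\geq 1054$.
The canonical class is $K=13\lambda-2\delta_0-3\delta_1-2\delta_2-\cdots-2\delta_9$. Hence
\[
 K\,=\,\tfrac{1}{66}\,\overline\cD\,+\,\tfrac{13}{66}\,\lambda\,+\,
 \text{an effective boundary divisor}.
\]
Since $\lambda$ is big, so is $K$. By \cite{HM}, pluricanonical forms extend to a
resolution of $\Mbar_{19}$.
\end{proof}

The rest of the paper proves Theorem~\ref{thm:class}. Let $\fM$ be the stack of integral
curves of arithmetic genus $19$ that are smooth, or have one node, or have one cusp.
It is smooth of dimension $54$, and the cuspidal curves have codimension two.
So its rational Picard group has basis $\lambda,\delta_0$, and Mumford's relation
$\kappa=12\lambda-\delta_0$ holds on $\fM$.

Let $\fM^\circ\subset\fM$ consist of the curves with no torsion-free sheaf $L$ of rank one
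such that $h^0(L)\geq 5$ and $h^1(L)\geq 5$. After adding or subtracting general points we
may take $\chi(L)=0$, so $\fM^\circ$ is open. It contains every singular curve whose
normalization is general. Indeed, the pullback of $L$ modulo torsion would have $h^0\geq5$
and $h^1\geq4$ in genus $18<5\cdot 4$. A smooth curve outside $\fM^\circ$ has a linear series
with Brill--Noether number $-6$. Brill--Noether loci with number at most $-2$ have
codimension at least two \cite{EH89}. Hence so does $\fM\setminus\fM^\circ$.

\begin{lemma}\label{lem:gap}
On a curve in $\fM^\circ$, let $E$ be torsion-free of rank two with $\chi(E)=0$ and
$h^0(E)\geq10$. Then $E$ has no saturated subsheaf $L$ of rank one with $|\chi(L)|\leq1$.
\end{lemma}

\begin{proof}
We have $h^0(L)+h^0(E/L)\geq10$, so one of $L$ and $E/L$ has $h^0\geq 5$ and $h^1\geq5$.
\end{proof}

A \emph{symplectic sheaf} on $C\in\fM$ is a torsion-free sheaf $E$ of rank two with a
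perfect alternating pairing $E\times E\to\omega_C$; cf.~\cite{Fa}. It has $\chi(E)=0$.
It is \emph{stable} if all subsheaves of rank one have $\chi<0$.
At a node or cusp, a torsion-free module is a sum of copies of $\cO$ and of its
normalization $\widetilde\cO$. The type $\cO\oplus\widetilde\cO$ does not occur, because
the generator of $\cO$ would pair with itself to a unit. So $E$ is either a vector bundle
with determinant $\omega_C$, or the direct image of a bundle with canonical determinant on
the normalization.

Let $\cN\to\fM^\circ$ be the relative moduli space of stable symplectic sheaves. We use
rational coefficients and ignore the automorphism $-1$. The locally free part of $\cN$ is
smooth over $\fM^\circ$ of relative dimension $54$, and its complement has fibers of
dimension at most $51$. We write $[\cN]$ for the class of the closure of the locally free
part. Let $\cB\subset\cN$ be the locus where $h^0\geq10$.

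The map $\cB\to\fM^\circ$ is proper. Indeed, a one-parameter family has a semistable limit
\cite{Si}. That limit is stable by Lemma~\ref{lem:gap}, and hence unique. The rescaled
pairing specializes to a nonzero map $E\to\mathcal{H}om(E,\omega)$ between stable sheaves
with $\chi=0$, so it stays perfect.

We recall the Lagrangian description of $\cB$ from \cite[\S5]{Muk}. Let $D$ be the divisor
of a nonzero section of $\omega_C$, and suppose $H^0(E(-D))=0$. Then $H^0(E(D))$ and
$H^0(E/E(-D))$ are Lagrangian in $H^0(E(D)/E(-D))$ for the residue pairing, and they meet
in $H^0(E)$. Choosing $D$ replaces the base by the Hodge bundle minus its zero section.
This does not change divisor classes, and we suppress it. Thus, for a family $\cE$ of
symplectic sheaves on a family $\pi$ of curves, the locus $h^0\geq10$ carries a localized
class of codimension $55$ that commutes with base change. By \cite{PR}, its image in the
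Chow ring of the base of $\pi$ equals
\begin{equation}\label{eq:lagrangian}
 2^{10}\,s_\rho(P_1,P_3,P_5,\ldots),\qquad\text{where}\quad
 P_j\,=\,-\tfrac{j!}{2}\,\ch_j(R\pi_*\cE).
\end{equation}
Here $s_\rho$ is the Schur function of the staircase $\rho=(10,9,\ldots,1)$, written in
power sums. Only odd power sums occur in it. We apply the localized class to $[\cN]$ and
push forward along $\cB\to\fM^\circ$. The result is our \emph{virtual class}
\begin{equation}\label{eq:virtual}
 a\lambda-b_0\delta_0\,\in\,\mathrm{Pic}(\fM^\circ)_{\mathbb{Q}}\,=\,\mathrm{Pic}(\fM)_{\mathbb{Q}}.
\end{equation}

\begin{theorem}\label{thm:transversal}
The fiber of $\,\cB\to\fM^\circ$ is empty over the general smooth curve and over the general
nodal curve. The fibers are finite outside a closed subset of codimension at least two.
\end{theorem}

This is proved in Section~\ref{sec4}. Away from that closed subset, $\cB$ has the expected
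dimension $53$, so its localized class is a positive combination of its components.
Therefore (\ref{eq:virtual}) is the class of an effective divisor that does not contain
$\Delta_0$. We let $\overline\cD$ be its closure in $\Mbar_{19}$. It will remain to show
that $a=845$ and $b_0=132$.

\section{Contact Matrices}\label{sec3}

Let $C$ be an integral curve with function field $F$. A \emph{contact matrix} of size $r$ is a
skew-symmetric $r\times r$ matrix $\varphi=A\,dz$ of rational differentials such that
\begin{equation}\label{eq:contact}
 \operatorname{rank}A=2,\qquad A\cdot A=0,\qquad A\cdot dA/dz=0.
\end{equation}
The first two conditions define a curve in the orthogonal Grassmannian $\mathrm{OGr}(2,r)$.
The third makes that curve tangent to the contact distribution. The \emph{traces} of $\varphi$ are
the tensors $T_n=\tr\bigl(\varphi(x_1)\cdots\varphi(x_n)\bigr)$ on $C^n$. We call $\varphi$
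\emph{semistable} if some $T_n$ is nonzero.

For a smooth point $p$, the \emph{order} $\ord_p$ of a tensor is the lowest total degree in
its Laurent expansion at $(p,\ldots,p)$. The part of that degree is its \emph{leading form}. We set
\[
 \pole_p(\varphi)\,=\,\sup\nolimits_n\,\bigl(-\ord_p(T_n)/n\bigr).
\]
A finite-dimensional space of rational sections of a bundle has a basis that is adapted to the
vanishing filtrations at two given points. In such a basis, the order of a tensor at either
point is the minimum of the orders of its terms.

Let $E=F^r/\ker A$, and let $s_1,\ldots,s_r\in E$ be the images of the unit vectors.
The plane $E$ has an alternating form with $s_i\wedge s_j=\varphi_{ij}$. Consider the
symmetric tensor
\[
 \tau(x,y)\,=\,\sum\nolimits_i s_i(x)\otimes s_i(y)\,\in\,E\otimes_\CC E .
\]
The last two conditions in (\ref{eq:contact}) say that $\tau$ \emph{vanishes to order two on the
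diagonal}. Equivalently, $\tau(x,x)=0$ and $\mu(\tau):=\sum_i s_i\wedge ds_i=0$.
The traces depend only on $\tau$ and $\wedge$. They all vanish if $\tau\in M\otimes_\CC M$ for a
line $M\subset E$. Given an $F$-basis $e_1,e_2$ of $E$, we write
\[
 \tau=\sum\tau^{ij}(x,y)\,e_i(x)\otimes e_j(y),\qquad d_p=\ord_p(e_1\wedge e_2),\qquad
 o_{ij}=\ord_p(\tau^{ij})+d_p .
\]

\begin{lemma}\label{lem:basis}
Let $\varphi$ be a semistable contact matrix.
\begin{enumerate}
\item[(a)] If $\,\pole_p(\varphi)\leq0$, then some basis has $o_{11},o_{12},o_{22}\geq0$.
\item[(b)] If $\,\pole_p(\varphi)<2$, then some basis has $o_{11}\geq-2$ and $o_{12},o_{22}\geq-1$.
Here the parity of $d_p$ can be prescribed.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\varphi=\sum A_k\,\omega_k$, with constant matrices $A_k$ and differentials $\omega_k$
of distinct orders $n_k$ at $p$. Then $\pole_p(\varphi)$ is the supremum of
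$-(n_{k_1}+\cdots+n_{k_n})/n$ over all words with $\tr(A_{k_1}\cdots A_{k_n})\neq0$.
Set $\alpha=1/2$ in (a) and $\alpha=2$ in (b), so that $\alpha>\pole_p(\varphi)$.

Let $O(r)$ act on the tuple $(A_k)$ by conjugation, and let $\CC^*$ scale $A_k$ with weight
$2(n_k+\alpha)$. Traces of words generate the $O(r)$-invariants \cite{Pr}. Those that are nonzero at
$(A_k)$ have positive weight. So $(A_k)$ is in the null cone of $O(r)\times\CC^*$, and some
one-parameter subgroup drives it to zero. Its $\CC^*$-component is positive, because some trace
is nonzero. We diagonalize its $O(r)$-component. After this constant change of basis,
$\tau=\sum s_i\otimes s_{i^*}$ for an involution $i\mapsto i^*$, and there are numbers
$w_i=-w_{i^*}$ with $\ord_p(s_i\wedge s_j)>w_i+w_j-\alpha$.

Choose $e_1=s_k$ and $e_2=s_l$ so as to minimize $\ord_p(s_k\wedge s_l)-w_k-w_l$.
By Cramer's rule, the two coordinates of $s_i$ have orders at least $w_i-w_k$ and $w_i-w_l$.
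Hence $o_{12}>-\alpha$ and $o_{11}+o_{22}>-2\alpha$. Multiplying $e_1$ by a local parameter
changes $(o_{11},o_{12},o_{22},d_p)$ by $(-1,0,1,1)$. This gives (a). In (b), two consecutive
choices achieve $(o_{11},o_{22})\geq(-2,-1)$ and $(o_{11},o_{22})\geq(-1,-2)$, and for the second we swap
$e_1$ and $e_2$.
\end{proof}

The next lemma is a variant of the key step in \cite{EH83,We}.

\begin{lemma}\label{lem:line}
Let $N_1,N_2$ be line bundles on a smooth curve $C$. Let $\eta\neq0$ be a tensor of rational
sections of $N_1$ and $N_2$ that vanishes to order two on the diagonal.
\begin{enumerate}
\item[(a)] If $C$ has genus one, $p-q$ is not torsion, and $\eta$ is regular outside $p,q$, then
$\deg N_1+\deg N_2-\ord_p\eta-\ord_q\eta\geq2$.
\item[(b)] If $C$ has genus two and $\eta$ is regular outside $p$, then
$\deg N_1+\deg N_2-\ord_p\eta\geq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use adapted bases. The leading form at $p$ is divisible by $(x-y)^2$, so it has at least three
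monomials. They come from three terms $s\otimes s'$ with distinct $s$ and distinct $s'$.
In (a), at most one element of each basis has its divisor supported on $\{p,q\}$.
So in one of the three terms both factors have a further zero. That term gives the inequality.

In (b), call $\deg N_i-\ord_p$ the defect of a section. The two defects in each of our terms add up
to the left side of the inequality. If that were at most $3$, then the defects $0$ and $1$ would both
occur for $N_1$ or for $N_2$. The ratio of two such sections would be a function of degree one.
\end{proof}

Now let $C$ be smooth and let $\varphi$ be semistable and regular outside $p,q$. Away from these
points, we enlarge the module generated by the $s_i$ to a bundle with determinant $\omega_C$.
A choice of bases at $p$ and $q$ extends this to a bundle $\cE$ with
$\det\cE=\omega_C(-d_pp-d_qq)$. For a line subbundle $M\subset\cE$, we write $\tau_N$ for the image
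of $\tau$ under $\cE\to N=\cE/M$.

\begin{remark}\label{rem:split}
Suppose $\tau_N=0$. Then $\tau$ induces a tensor $\eta$ of sections of $M$ and $N$. It is nonzero by
semistability, it vanishes to order two on the diagonal, and $T_2=\pm2\,\eta(x,y)\,\eta(y,x)$.
So $\ord_p\eta+d_p\geq-\pole_p(\varphi)$, and likewise at $q$. Lemma~\ref{lem:line} then gives
$\pole_p(\varphi)+\pole_q(\varphi)\geq2$ in case (a), and $\pole_p(\varphi)\geq2$ in case (b).
In the next two proofs we may therefore assume that $\tau_N\neq0$ for all $M$.
\end{remark}

\begin{proposition}\label{prop:end}
Let $C$ be smooth of genus two, or integral of arithmetic genus one. If a semistable contact matrix
$\varphi$ is a section of $\omega_C$ outside a smooth point $p$, then $\pole_p(\varphi)>0$.
\end{proposition}

\begin{proof}
Suppose $\pole_p(\varphi)\leq0$. In genus one, the differentials in question have order at most $0$ at $p$,
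with equality only for the generator $dz$ of $H^0(\omega_C)$. So each $T_n$ is a multiple of $dz^{\otimes n}$.
It vanishes on the diagonal since $A$ is nilpotent. Hence $T_n=0$ for all $n$, a contradiction.

In genus two, take the basis in Lemma~\ref{lem:basis}(a). Then $\deg\cE=2-d_p$ and $\ord_p\tau\geq-d_p$.
Lemma~\ref{lem:line}(b) for $\tau_N$ gives $2\deg N\geq4-d_p$, that is, $\deg M\leq-d_p/2$.
Hence every nonzero section that is regular outside $p$ has order at most $-d_p/2$. So $\tau$ involves only
sections of order exactly $-d_p/2$, and these are determined by their leading coefficients in $\cE_p$.
Now $\tau(x,x)=0$ forces $\tau=0$.
\end{proof}

The following is our main result in this section. It is the only place where the size of $\varphi$ matters.

\begin{proposition}\label{prop:bridge}
Let $C$ be an elliptic curve with very general points $p,q$. Let $\varphi$ be a semistable contact matrix
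of size at most $10$ that is regular outside $p,q$. If $\,\pole_p(\varphi)\leq0$, then $\pole_q(\varphi)\geq2$.
\end{proposition}

\begin{proof}
Suppose $\pole_q(\varphi)<2$. Choose bases by Lemma~\ref{lem:basis}(a) at $p$ and by Lemma~\ref{lem:basis}(b)
at $q$, with $d_p+d_q$ odd. After rescaling them, $d_p=-n$ and $d_q=n-1$ with $n\in\{0,1\}$. Then $\cE$ has degree one,
\begin{equation}\label{eq:orders}
 \ord_p\tau\geq n,\qquad\ord_q\tau\geq-1-n,
\end{equation}
and the part of $\tau$ of degree $-1-n$ at $q$ is a scalar form times $e_1\otimes e_1$.
Lemma~\ref{lem:line}(a) for $\tau_N$ gives $2\deg N\geq1$. So $\cE$ is stable.

We make $\cE$ explicit. Write $C=\CC/(\ZZ+\ZZ\Omega)$ and $q=0$, and view $p$ as a complex number.
Let $\theta=\theta_1(\,\cdot\,|\,\Omega)$ be the odd Jacobi theta function, and let
$\sigma=\bigl(\theta_3(\,\cdot\,|\,2\Omega),\,\theta_2(\,\cdot\,|\,2\Omega)\bigr)$.
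This vector, familiar from Baxter's eight-vertex model, is even and nowhere zero. It satisfies the classical identity
\begin{equation}\label{eq:theta}
 \sigma(x)\wedge\sigma(y)\,=\,\theta\bigl(\tfrac{x+y}{2}\bigr)\,\theta\bigl(\tfrac{x-y}{2}\bigr).
\end{equation}
The vector $\sigma(x-np)$ is a section of the direct image of a degree one line bundle under a $2$-isogeny.
That bundle is stable and has the same determinant as $\cE$. By Atiyah \cite{At}, it is isomorphic to $\cE$.
Put $f=\theta(x-p)/\theta(x)$. We obtain the rational sections
\[
 v_j\,=\,\sigma(x+2jp)\,f^{\,j+n/2}\qquad\text{for }j\in\ZZ+n/2 .
\]
They have order $j+n/2$ at $p$ and $-j-n/2$ at $q$. By stability, a nonzero section that is regular outside $p,q$ has
$\ord_p+\ord_q\leq0$, with equality only for multiples of some $v_j$.
By (\ref{eq:orders}), every term of $\tau$ in an adapted basis has some $v_j$ as a factor.

Consider a nonzero component of $\tau$ at $q$ of bidegree $(k,l)$, where $k+l=-1-n$. It is a multiple of $e_1\otimes e_1$.
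It also lies in $\ell_k\otimes\cE_q+\cE_q\otimes\ell_l$, where $\ell_k$ is the direction at $q$ of the $v_j$ of order $k$.
So $e_1$ spans $\ell_k$ or $\ell_l$. The direction of $v_j$ is $\sigma(2jp)$. By (\ref{eq:theta}), it determines $j$ up to sign.
Hence at most two unordered bidegrees occur, and they belong to $v_j$ and $v_{-j}$ for one $j$.
A single one cannot vanish on the diagonal. So either none occurs, or $j\neq0$.

For $m\neq0$, the elliptic function $h_m=\theta(x-mp)\,\theta(x)^{-1}f^{-m}$ has order at least $-m$ at $p$,
order $m-1$ at $q$, and no other poles. Subtracting two symmetric products, we therefore find
\begin{equation}\label{eq:shape}
 \tau\,=\,\gamma_+\,v_j\cdot(h_{2j}v_j)\,+\,\gamma_-\,v_{-j}\cdot(h_{-2j}v_{-j})\,+\,\sum\nolimits_{i\geq0}c_i\,v_i\cdot v_{-i}.
\end{equation}
Indeed, the remainder has orders at least $n$ at $p$ and $-n$ at $q$, so it involves only the products $v_i\cdot v_{-i}$.
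A product $s\cdot s'$ contributes $s\wedge ds'+s'\wedge ds$ to $\mu(\tau)$. By (\ref{eq:theta}), and up to the common factor $-f^n\,dx$,
each of the first two products in (\ref{eq:shape}) contributes
\[
 \theta'(0)\,\theta(x-2jp)\,\theta(x+2jp)/\theta(x),
\]
while $v_i\cdot v_{-i}$ contributes $\,\theta(x)\bigl(\theta'(2ip)+2i\,\theta(2ip)\,f'/f\bigr)$.
The latter is regular at $x=0$. So $\mu(\tau)=0$ gives $\gamma_++\gamma_-=0$.
On the diagonal, the first two products equal $f^n\sigma(x\pm2jp)^2\,\theta(x\mp2jp)/\theta(x)$.
So $\tau(x,x)=0$ gives $\gamma_+=\gamma_-$. Hence $\gamma_+=\gamma_-=0$.

Now $\tau=\sum c_i\,v_i\cdot v_{-i}$. Its rank is at most $10$, so at most five $c_i$ are nonzero.
From $\tau(x,x)/f^n=0$ at $x=0$, and from $\mu(\tau)=0$, we get $\sum_ic_i\,\Phi(2ip)=0$ for five entire functions $\Phi(w)$.
These are the three coordinates of $\sigma(w)^2$, together with $\theta'(w)$ and $w\,\theta(w)$.

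These five functions are linearly independent. Only the last one changes under $w\mapsto w+2$. Under $w\mapsto w+2\Omega$,
the first three have the same multiplier as $\theta$, while $\theta'$ picks up an additional multiple of $\theta$.
Their span thus has a basis with vanishing orders $0=m_1<\cdots<m_5$ at $w=0$. For distinct $i_1,\ldots,i_5\geq0$,
the determinant of $\bigl(\Phi_k(2i_lp)\bigr)$ is a power series in $p$. Its coefficient of $p^{m_1+\cdots+m_5}$ is a nonzero multiple of the
generalized Vandermonde determinant $\det(i_l^{m_k})\neq0$. So all these determinants are nonzero for $p$ outside a countable set.
We conclude that $\tau=0$, which is a contradiction.
\end{proof}

\section{Chains of Elliptic Curves}\label{sec4}

We call an integral nodal curve $C$ of genus $g$ \emph{special} if one of the following holds:
\begin{itemize}
\item[(i)] $C$ has a semistable contact matrix of size at most $10$ with entries in $H^0(\omega_C)$;
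\item[(ii)] $C$ is smooth, and $\Sym^2H^0(L)\to H^0(L^2)$ has a kernel for some $L$ of degree at most $g-1$.
\end{itemize}
These are constructible conditions. For the general curve, (ii) was excluded in \cite{Te03}.

A \emph{chain} is a stable curve $C_1\cup\cdots\cup C_\ell\cup C_{\ell+1}$, with $q_i\in C_i$ glued to $p_{i+1}\in C_{i+1}$.
Here $(C_i,p_i,q_i)$ is a very general two-pointed elliptic curve for $i\leq\ell$, and $p_1$ is an auxiliary point.
The \emph{end} $(C_{\ell+1},p_{\ell+1})$ is an arbitrary pointed curve as in Proposition~\ref{prop:end}.

\begin{proposition}\label{prop:chain}
Consider a family over $\CC[[t]]$ whose special fiber is a chain and whose geometric generic fiber $C$ is integral.
If the end has a node, assume that it persists in $C$. Then $C$ is not special.
\end{proposition}

\begin{proof}
We allow finite base changes. Let $\varphi$ be as in (i). The generic point of $C_i$ defines a lattice in $H^0(\omega_C)$.
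By semistable reduction for $O(r)$ \cite[Lemma 5.3]{Mum}, some conjugate of $t^{-m_i}\varphi$ has entries in that lattice
and has a semistable reduction $\varphi_i$. This is a contact matrix on $C_i$, regular outside the attaching points.
Its traces are the reductions of $t^{-nm_i}T_n$.

Let $zw=t^e$ be the equation of the node $q_i=p_{i+1}$, where $z$ is a coordinate on $C_i$. Expand
$T_n=\sum_{I\in\ZZ^n}c_I\,z^I\prod_k dz_k/z_k$. Integrality along $C_i$ and $C_{i+1}$ means that
\[
 \operatorname{val}(c_I)\geq nm_i\qquad\text{and}\qquad\operatorname{val}(c_I)+e|I|\geq nm_{i+1},
\]
where $|I|$ is the sum of the entries of $I$. The terms that survive on $C_i$ satisfy the first bound with equality.
So they have $|I|\geq ns$, where $s=(m_{i+1}-m_i)/e$. Hence $\pole_{q_i}(\varphi_i)\leq1-s$.
By symmetry, $\pole_{p_{i+1}}(\varphi_{i+1})\leq1+s$. Therefore
\[
 \pole_{q_i}(\varphi_i)+\pole_{p_{i+1}}(\varphi_{i+1})\,\leq\,2 .
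\]
We have $\pole_{p_1}(\varphi_1)\leq0$. By Proposition~\ref{prop:bridge} and induction, $\pole_{p_i}(\varphi_i)\leq0$ for all $i$.
For $i=\ell+1$, this contradicts Proposition~\ref{prop:end}.

In case (ii), the chain is of compact type. Let $\eta\neq 0$ be in the kernel, and let $d=\deg L$. Being symmetric, $\eta$ vanishes to
order two on the diagonal. It has a nonzero limit $\eta_i$ in the degree $d$ aspect of $L$ on $C_i$.
The same expansion at the node gives the familiar inequality $\ord_{q_i}\eta_i+\ord_{p_{i+1}}\eta_{i+1}\geq2d$ of \cite{EH83}.
By Lemma~\ref{lem:line}(a), $\ord_{p_i}\eta_i$ increases by at least two at each step, so it is at least $2\ell$ on the end.
There we apply Lemma~\ref{lem:line} once more, with an auxiliary point $q$ in genus one. We get $d\geq g$.
\end{proof}

In particular, the general smooth curve and the general irreducible one-nodal curve are not special.
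We treat divisors by restricting them to $\Mbar_{2,1}$, following an idea in \cite{EH89,FJP22}.

\begin{corollary}\label{cor:divisor}
The general curve of any irreducible divisor $\cZ\subset\M_{19}$ is not special.
\end{corollary}

\begin{proof}
Suppose it is special. By Proposition~\ref{prop:chain}, the closure $\overline\cZ$ contains no chain with smooth end.
Write its class as $a'\lambda-\sum b'_i\delta_i$, and set $b'_i=b'_{19-i}$ for $i>9$. We have $a'>0$, as one sees from a general
complete intersection curve in the Satake compactification.

Map $\Mbar_{2,1}\to\Mbar_{19}$ by attaching $17$ fixed very general elliptic curves in a row. Since
$10\lambda=\delta_0+2\delta_1$ in genus two, the pullback of $\overline\cZ$ has class
\[
 b'_2\,\psi+(a'/10-b'_0)\,\delta_0+(a'/5-b'_1)\,\delta_1 .
\]
It misses $\M_{2,1}$ and the general point of $\Delta_1$, so it is a multiple of $\delta_0$. Hence $b'_2=0$ and $a'=5b'_1$.

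Next, take a general curve of genus $i$, where $1\leq i\leq 15$. Attach a general curve of genus $17-i$ at a fixed general point,
and a general curve of genus two at a moving point. These test curves sweep out a stratum whose closure contains chains.
So they do not lie in $\overline\cZ$, and the intersection number $(2i-1)b'_2+b'_{i+2}-b'_i$ is nonnegative. We find
$b'_1\leq b'_3\leq\cdots\leq b'_{17}=b'_2=0$. This contradicts $a'>0$.
\end{proof}

It remains to produce contact matrices from bundles. We use the Gaussian map of Arbarello and Cornalba \cite{AC}.

\begin{proof}[Proof of Theorem~\ref{thm:transversal}]
Let $\cZ$ be one of $\M_{18}$, $\M_{19}$, $\Delta_0\subset\fM$, or an irreducible divisor in $\M_{19}$.
Suppose the general $C\in\cZ$ has a stable vector bundle $E$ with $\det E=\omega_C$ and $h^0(E)\geq10$.
In the last case, suppose it has a positive-dimensional family of these. We take $(C,E)$ general in an irreducible family
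that dominates $\cZ$, with positive-dimensional fibers in the last case. By generic smoothness, every tangent vector $\xi$ to $\cZ$
lifts to a locally trivial first-order deformation of $(C,E)$ to which all sections extend.

Let $\tau=\sum s_i\otimes s_i$ be in the kernel of the Mukai--Petri map
\begin{equation}\label{eq:petri}
 \Sym^2H^0(E)\,\to\,H^0(\Sym^2E).
\end{equation}
The deformation is given by a \v{C}ech cocycle of operators $\xi\,\partial+R$ on $E$, where $R$ is linear, and each
$(\xi\,\partial+R)s_i$ is a coboundary. We wedge with $s_i$ and sum. The term $R$ drops out because $\tau(x,x)=0$.
So $\xi\cdot\mu(\tau)=0$ in $H^1(\omega_C)$. The quadratic differential $\mu(\tau)$ has at most simple poles at the branches
of a node. By Serre duality, it is zero in the first three cases. In the last case, it lies in the conormal line of $\cZ$.

The target of (\ref{eq:petri}) has dimension $3g-3\leq54$. So in the first three cases, any ten sections give
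$\tau\neq0$ of rank at most $10$ with $\mu(\tau)=0$. We claim that such a $\tau$ also exists in the last case.
If $h^0(E)=10$, then the tangent space to the fiber of $\cB$ is the annihilator of the image of (\ref{eq:petri}), see \cite{BF,Muk}.
It is nonzero, so the kernel has dimension at least two, and we can solve $\mu(\tau)=0$. If $h^0(E)\geq11$, then eleven
sections give a space of dimension at least $66-54-1$ on which $\mu(\tau)=0$. It contains a nonzero tensor with vanishing determinant.

Write $\tau=\sum_{i=1}^rs_i\otimes s_i$ with linearly independent $s_i$ and $r\leq10$. Suppose first that the $s_i$ generate $E$
generically. Then $\varphi=(s_i\wedge s_j)$ is a contact matrix. If all its traces vanished, its coefficient matrices would
generate a nilpotent algebra, and so have a common kernel vector. This would be a section $s\neq0$ with $s\wedge s_j=0$
for all $j$, which is absurd. So (i) holds. Otherwise the $s_i$ lie in a subsheaf $L$ of rank one, and $\chi(L)<0$ by stability.
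Then (ii) holds for $C$ or, if $C$ is nodal, for its normalization. Each outcome contradicts
Proposition~\ref{prop:chain} or Corollary~\ref{cor:divisor}.

Finally, a sheaf in $\cB$ on the general nodal curve that is not locally free comes from a stable bundle on the general curve of
genus $18$. We excluded this as well. The locus of positive-dimensional fibers is closed, since $\cB\to\fM^\circ$ is proper,
and we have shown that it contains no divisor.
\end{proof}

\section{Nodes and Cusps}\label{sec5}

We now express $a$ and $b_0$ as residues. Let $t_1,t_3,t_5,\ldots$ be variables, where $t_j$ has weight $j$. Set
\[
 W=\sum_{j\text{ odd}}t_ju^j,\qquad X=W',\qquad S=\sinh W,\qquad c=\coth(W/2).
\]
Primes denote derivatives in $u$, and dots denote derivatives in $W$. For a polynomial $F$ in the $t_j$, let
$\langle F\rangle=s_\rho(\partial/\partial t)F|_{t=0}$. This sees only weight $55$, and
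$\langle\exp\sum t_jP_j\rangle=s_\rho(P)$. For a Laurent series $F$ in $u$, we abbreviate
\[
 [F]\,=\,2^{-27}\,\langle\,\Res_{u=0}F\,du\,\rangle .
\]
We also need the following power series, which is even in both variables:
\begin{equation}\label{eq:LG}
 \mathcal{G}(\xi_1,\xi_2)\,=\,\frac{1}{2\xi_1\xi_2}
 \left(\frac{\sinh\frac{W(\xi_1)+W(\xi_2)}{2}}{\xi_1+\xi_2}-\frac{\sinh\frac{W(\xi_1)-W(\xi_2)}{2}}{\xi_1-\xi_2}\right).
\end{equation}
Put $G=\mathcal{G}(u,u)$ and $G_{12}=\partial_1\partial_2\mathcal{G}(u,u)$. Taylor expansion gives
\begin{equation}\label{eq:G}
\begin{aligned}
 4G&=-\frac{X}{u^2}+\frac{S}{u^3},\\
 16\,G_{12}&=\frac{X^3-2X''}{3u^2}+\frac{4X'+SX^2}{u^3}-\frac{(4+6\cosh W)X}{u^4}+\frac{10S}{u^5}.
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:residues}
The coefficients of the virtual class (\ref{eq:virtual}) satisfy
\begin{align*}
 a-10b_0&\,=\,\bigl[\,(4G_{12}-X^2G)\,c\,X^{17}u^{-34}\,\bigr],\\
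 12b_0-a&\,=\,\bigl[\,\bigl(2X^2G\,c-\tfrac{2}{17}(18\,G''c+XG'\dot c)\bigr)X^{17}u^{-34}\,\bigr].
\end{align*}
\end{proposition}

To prepare for the proof, fix a general curve $\Gamma$ of genus $18$. For $(y,z)\in\Gamma^2$, contract the subscheme
$Z=y+z$ to a point. The result is a map $\nu\colon\Gamma\to C$ onto a curve with a node, or with a cusp if $y=z$.
This defines $\iota\colon\Gamma^2\to\fM^\circ$. Let $\Delta$ be the diagonal of $\Gamma^2$. Let $f$ and $K=34f$ be the point class
and the canonical class of $\Gamma$, with pullbacks $f_i$ and $K_i$. We also write $Z$ for the universal divisor, and
$\pi_*$ for integration along $\Gamma$. Then $\pi_*(KZ)=K_1+K_2$ and $\pi_*(Z^2)=2\Delta-K_1-K_2$.

Since $\nu^*\omega_C=\omega_\Gamma(Z)$, we find $\iota^*\lambda=\pi_*\bigl((K+Z)Z\bigr)/2=\Delta$ and
$\iota^*\kappa=K_1+K_2+2\Delta$. By Mumford's relation,
\begin{equation}\label{eq:pullback}
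 \iota^*(a\lambda-b_0\delta_0)\,=\,b_0(K_1+K_2)+(a-10b_0)\,\Delta .
\end{equation}
This class has degree $34(12b_0-a)$ on the diagonal.

We describe sheaves on $C$ by a symplectic version of Bhosle's generalized parabolic bundles \cite{Bh}.
Let $\widetilde E$ be a rank two bundle on $\Gamma$ with determinant $\omega_\Gamma(Z)$. The residue pairing makes
$\widetilde E|_Z$ a symplectic space of dimension four. Each Lagrangian plane $\Lambda$ in it defines a symplectic sheaf
\begin{equation}\label{eq:glue}
 E\,=\,\ker\bigl(\nu_*\widetilde E\to\widetilde E|_Z/\Lambda\bigr),\qquad\text{where}\quad\widetilde E|_Z/\Lambda=\Lambda^\vee .
\end{equation}

\begin{lemma}\label{lem:compare}
Suppose $h^0(E)\geq10$. If $E$ is stable or $\widetilde E$ is semistable, then both are stable.
The class (\ref{eq:pullback}) is the direct image of the localized class of $\{h^0(E)\geq10\}$
on the space of pairs $(\widetilde E,\Lambda)$ with $\widetilde E$ stable.
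\end{lemma}

\begin{proof}
The saturated rank one subsheaves of $E$ are $L=E\cap\nu_*\widetilde L$ for line subbundles $\widetilde L\subset\widetilde E$.
We have $0\leq\chi(\widetilde L)-\chi(L)\leq2$ and $\chi(\widetilde E)=2$. Either hypothesis gives $\chi(L)\leq1$.
By Lemma~\ref{lem:gap}, $\chi(L)\leq-2$, and so $\chi(\widetilde L)\leq0$. This proves the first claim.

Consider the map from the pairs with $E$ stable to $\cN\times_{\fM^\circ}\Gamma^2$. It is an isomorphism over the locally free sheaves,
where $\widetilde E=\nu^*E$, and these pairs are dense. The map is proper. Indeed, in a one-parameter family, $E$ prescribes
$\widetilde E$ at the generic point of the special fiber. This determines a unique vector bundle on the regular surface, with the
required determinant, and $\Lambda$ has a unique limit. The resulting sheaf (\ref{eq:glue}) agrees with $E$ in codimension one, and so it equals $E$.
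By the fiber dimensions in Section~\ref{sec2}, $\iota^![\cN]$ is the class of the closure of the locally free sheaves.
The second claim now follows from the projection formula.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:residues}]
Fix $p_0\in\Gamma$, and let $N$ be the moduli space of stable bundles with determinant $\omega_\Gamma(Z+p_0)$.
Their Hecke modifications $\widetilde E$ at $p_0$ form a $\mathbb{P}^1$-bundle $H\to N$. All these $\widetilde E$ are semistable, and over
the stable ones $H$ is a $\mathbb{P}^1$-bundle in a second way. On an \'etale cover of $\Gamma^2$, where $\cO(Z-2p_0)$ has a square root,
the family of the spaces $H$ is a product. The normalized universal bundle has Chern roots $\pm x+(K+Z)/2$.
In the notation of \cite[\S2--3]{LNP},
\[
 x^2=u^2-\psi-hf,\qquad h=\alpha/2+u,\qquad u^2=\beta/4,\qquad\psi^2=\gamma f .
\]
Here $\alpha,\beta,\gamma$ are Newstead's classes on $N$, and $\psi\in H^1(\Gamma)\otimes H^3(N)$.
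The class $u$ has degree $1$ on the fibers of the first bundle structure and degree $-1$ on those of the second.
By Lemma~\ref{lem:compare} and (\ref{eq:lagrangian}), we obtain (\ref{eq:pullback}) as follows.
Integrate $-u\cdot\exp\sum t_jP_j$ over $\Lambda$ and over $H$, take the component in $H^2(\Gamma^2)$, and apply $2^{10}\langle\,\cdot\,\rangle$.

We discard all classes of degree above two on $\Gamma^2$. By (\ref{eq:glue}) and Grothendieck--Riemann--Roch,
$P_j$ is the sum of $-\pi_*\bigl(x^{j+1}/(j+1)+jx^{j-1}Z^2/8\bigr)$ and half the $j$th power sum of the Chern roots of $\Lambda^\vee$.
The Chern roots of $\widetilde E|_Z$ may be taken to be $\pm x(y)$ and $\pm x(z)$.
The tangent space of the Lagrangian Grassmannian is $\Sym^2\Lambda^\vee$. Summing over its four torus-fixed points gives (\ref{eq:LG}).
So the integral of $\exp\sum t_jP_j$ over $\Lambda$ equals
\begin{equation}\label{eq:integrand}
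 \exp(Ah-B\gamma/2)\cdot\bigl(1-X(2\Delta-K_1-K_2)/8\bigr)\cdot\mathcal{G}\bigl(x(y),x(z)\bigr),
\end{equation}
where $A=W/(2u)$ and $B=(X-W/u)/(4u^2)$.

Thaddeus' formula \cite{Th}, \cite[\S2]{LNP} states that, for $m+2n+3p=51$ and $q=m+p-17$,
\[
 \int_N\alpha^m\beta^n\gamma^p\,=\,(-1)^p\,\frac{18!\,m!}{(18-p)!\,q!}\,2^{34-p}\,(2^q-2)\,B_q .
\]
Here $B_q$ is the Bernoulli number, and the integral is zero for $q<0$. Integration along $H\to N$ turns $u\,e^{Au}$ into $\cosh(Au)$.
Since $1/\sinh w=\sum(2-2^q)B_qw^{q-1}/q!$, we get, for all power series $A,B,F$ in $u^2$,
\begin{equation}\label{eq:thaddeus}
 \int_H-u\,F\exp(Ah-B\gamma/2)\,=\,2^{-35}\Res_{u=0}\,F\,(2A+4u^2B)^{18}\coth(uA)\,u^{-34}\,du .
\end{equation}
For our $A$ and $B$, applying $2^{10}\langle\,\cdot\,\rangle$ turns this into $4[F\,c\,X^{18}u^{-34}]$.
We differentiate (\ref{eq:thaddeus}) in $A$ and $B$. This shows that an additional factor $h$ multiplies the integrand by
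$36/X+2u\dot c/c$, and that a factor $\gamma$ multiplies it by $-144u^2/X$.

We extract the coefficient of $\Delta$. The expansion of $\mathcal{G}$ in (\ref{eq:integrand}) contributes multiples of
$f_1$ and $f_2$, and the term $\psi(y)\psi(z)\,G_{12}/(4u^2)$. The integral is invariant under the mapping class group, so we may replace
$\psi(y)\psi(z)$ by a multiple of $\gamma\,(\Delta-f_1-f_2)$. Restricting to the diagonal shows that the multiple is $-1/36$.
Hence the coefficient of $\Delta$ is obtained from $F=G_{12}/X-XG/4$. This is the first formula.

On the diagonal, the middle factor in (\ref{eq:integrand}) is $1+17Xf$. The coefficient of $f$ in the last factor is
\[
 -h\,\frac{G'}{2u}+\frac{\gamma}{2}\cdot\frac{G''-G'/u}{4u^2}.
\]
So the degree $34(12b_0-a)$ is obtained from $F=17XG-18G''/X-G'\dot c/c$. This is the second formula.
\end{proof}

\section{The Staircase}\label{sec6}

We evaluate Proposition~\ref{prop:residues} with two classical properties of $s_\rho$.
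The first is the binomial formula \cite[I.3, Example 10]{Mac}, \cite{OO}. If $P_j=m+\sum_{k\geq1}\binom{j}{k}y_k$, then
\begin{equation}\label{eq:binomial}
 s_\rho(P)\,=\,\sum_{\mu\subseteq\rho}\,\frac{\dim(\rho/\mu)}{|\rho/\mu|!}\,s_\mu(y)\prod_{\square\in\rho/\mu}\bigl(m+\mathrm{content}(\square)\bigr).
\end{equation}
Here $\dim$ counts standard tableaux, and the $y_k$ are power sums. For $|m|=0,1,\ldots,9$, the product vanishes unless $\mu$
contains a whole diagonal of $\rho$. This requires $|\mu|$ to be at least
\begin{equation}\label{eq:thresholds}
 25,\ 30,\ 24,\ 28,\ 21,\ 24,\ 16,\ 18,\ 9,\ 10,\quad\text{respectively}.
\end{equation}
Multiplication by $X,X',X''$ corresponds to differentiation in $y_1,y_2,y_3$. So the bracket of
$X^i(X')^j(X'')^ke^{mW}$ times any power of $u$ is zero if $i+2j+3k$ is below the threshold (\ref{eq:thresholds}).

The second property concerns the Virasoro operators
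\[
 L_{2m}\,=\,\sum_j(j+2m)\,t_{j+2m}\frac{\partial}{\partial t_j}\,+\,\frac12\sum_{i+j=2m}ij\,t_it_j .
\]
We have $\langle L_{2m}F\rangle=0$ for all polynomials $F$ and $m\geq1$. Indeed, by the boson--fermion correspondence \cite{KR},
the adjoint of $L_{2m}$ acts on Schur functions by removing rim hooks of size $2m$. The staircase has no hooks of even size.

The series $c$ has powers of $t_1$ in its denominators. These cancel in Proposition~\ref{prop:residues}, but not in the individual terms
below. To control them, put
\[
 Y\,=\,X-S/u\,=\,v\,u^2+\bigl(4t_5-\tfrac12t_1^2t_3-\tfrac1{120}t_1^5\bigr)u^4+\cdots,\qquad v=2t_3-\tfrac16t_1^3 .
\]
We extend $\langle\,\cdot\,\rangle$ linearly to Laurent polynomials in $t_1$, in such a way that
\begin{equation}\label{eq:extension}
 \langle v^{19}/t_1^2\rangle\,=\,\langle L_2(v^{18}/t_1)\rangle\,=\,0 .
\end{equation}
This is achieved by choosing the values on $t_3^{19}/t_1^2$ and then on $t_3^{17}t_5/t_1$. Now we can define
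\[
\begin{gathered}
 I_1=[X^{20}c\,u^{-36}],\quad I_2=[X^{18}c\,u^{-38}],\quad I_3=[X^{19}\dot c\,u^{-37}],\quad I_4=[X^{20}\ddot c\,u^{-36}],\\
 J_1=[X^{17}X'c\,u^{-37}],\qquad J_2=[X^{17}X''c\,u^{-36}],\qquad J_3=[X^{18}X'\dot c\,u^{-36}].
\end{gathered}
\]

\begin{lemma}\label{lem:relations}
These seven numbers satisfy
\begin{gather}
 a-10b_0=\tfrac13I_1-\tfrac52I_2+J_1-\tfrac16J_2,\label{eq:first}\\
 12b_0-a=-\tfrac12I_1+\tfrac1{34}\bigl(18J_2-90J_1+213I_2+J_3-3I_3\bigr),\label{eq:second}\\
 18J_1=37I_2-I_3,\qquad19J_3=36I_3-I_4,\qquad9(J_1+J_2)+I_1+J_3=0.\label{eq:three}
\end{gather}
\end{lemma}

\begin{proof}
Insert (\ref{eq:G}) into Proposition~\ref{prop:residues}, and use
\[
 Sc=1+\cosh W,\quad(\cosh W-1)\,c=S,\quad S\dot c=-c,\quad(\cosh W-1)\,\dot c=-1 .
\]
The terms that no longer contain $c$ or $\dot c$ have $|m|\leq1$ and $i+2j+3k\leq20$. They vanish by (\ref{eq:thresholds}).
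What remains is (\ref{eq:first}) and (\ref{eq:second}). The first two relations in (\ref{eq:three}) say that the derivatives of
$X^{18}c\,u^{-37}$ and $X^{19}\dot c\,u^{-36}$ have no residue.

For the third relation, consider $\mathcal{L}=\sum_{m\geq0}u^{2m}L_{2m}$. This is multiplication by $u^2X^2/2$ plus a derivation, which sends
\[
 W\mapsto uX+\tfrac12u^2X'\qquad\text{and}\qquad X\mapsto X+\tfrac54uX'+\tfrac14u^2X'' .
\]
The series $(X^{18}-Y^{18})\,c$ has polynomial coefficients, and $Y^{18}c=2v^{18}u^{35}/t_1+O(u^{37})$.
By (\ref{eq:extension}), only $L_0$ contributes to $[u^{-38}\mathcal{L}(X^{18}c)]$. It multiplies by the weight $55$. Hence
\[
 55I_2\,=\,\tfrac12I_1+18\bigl(I_2+\tfrac54J_1+\tfrac14J_2\bigr)+I_3+\tfrac12J_3 .
\]
Together with the first relation in (\ref{eq:three}), this gives the third.
\end{proof}

The numbers $I_1,\ldots,I_4$ involve only $X$ and $W$. They are governed by the polynomial $U(\epsilon,m)$
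that is obtained from $s_\rho$ by setting $P_j=m+j\epsilon$. Namely,
\begin{equation}\label{eq:U}
 [X^ie^{mW}u^{i-56}]\,=\,2^{-27}\,(\partial_\epsilon^iU)(0,m).
\end{equation}
Expanding $S$ and $\cosh W$ into exponentials, we obtain from (\ref{eq:U}) the numbers
\[
\begin{gathered}
 p_i=[X^iS^{19-i}u^{i-56}],\qquad q_i=[X^iS^{19-i}\cosh W\,u^{i-56}],\\
 r_i=[X^iS^{17-i}(1+\cosh W)\,u^{i-56}].
\end{gathered}
\]
They vanish for $i\geq13$, by (\ref{eq:thresholds}). The others are listed in Table~\ref{tab}.

\begin{table}[ht]
\centering\small
\caption{The values that determine the class of $\overline\cD$.}\label{tab}
\begin{tabular}{rrrr}
\toprule
$i$&$p_i$&$q_i$&$r_i$\\
\midrule
0&478900103660019712&4626171131155202756&44321893190421144\\
1&126073747035584700&1386289773752688640&9904510519566960\\
2&29747850468864000&379386130009698768&1937212674210528\\
3&6164738342780160&93379544315031552&322640901070056\\
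4&1092231625705472&20267027786096814&44063374223460\\
5&159440978300604&3778574704797696&4673135508420\\
6&18179408322560&583755781469080&353644727480\\
7&1489977608680&70939616829440&16457064400\\
8&75835499520&6252712320474&335558136\\
9&1715620158&346393318400&$-4$\\
10&1024&8680905360&$-176$\\
11&$-4200$&46080&0\\
12&0&$-71830$&0\\
\bottomrule
\end{tabular}
\end{table}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Write $\Sigma_n(p)=\sum_i(-1)^{i+1}\binom{n}{i}p_i$, and likewise for $q$ and $r$. Table~\ref{tab} gives
\[
\begin{array}{ll}
 \Sigma_{18}(p)=-6248822000512,\qquad&\Sigma_{18}(r)=-9782255787272,\\
 \Sigma_{20}(p)=14201478400,&\Sigma_{19}(r)=-2158594134424,\\
 \Sigma_{20}(q)=-14201479682,&\Sigma_{20}(r)=-7100721948.
\end{array}
\]
In each $I_k$ we write the power $X^n$ as $Y^n+(X^n-Y^n)$. The part $Y^n$ has no residue in $I_1$ and $I_4$.
In $I_3$ its residue is $-2v^{19}/t_1^2$. In $I_2$ its residue is
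\[
 \tfrac45\,L_2(v^{18}/t_1)\,+\,\tfrac15\,v^{19}/t_1^2\,+\,\tfrac85\,t_1v^{18},
\]
as one checks from the expansion of $Y$ and from $L_2=t_1^2/2+3t_3\partial_{t_1}+5t_5\partial_{t_3}+\cdots$.
By (\ref{eq:extension}), only the last summand counts. It contributes $\frac85[Y^{18}Su^{-38}]=-\frac85\Sigma_{18}(p)$.

We expand $X^n-Y^n$ by the binomial theorem, and we use
\[
\begin{gathered}
 Sc=1+\cosh W,\qquad S\dot c=-c,\\
 S\ddot c=1-2\dot c,\qquad S^2\ddot c=2c+S,\qquad S^3\ddot c=2(1+\cosh W)+S^2 .
\end{gathered}
\]
Dropping the terms that vanish by (\ref{eq:thresholds}), we arrive at
\[
\begin{array}{ll}
 I_1=\Sigma_{20}(p)+\Sigma_{20}(q),\quad&I_2=\Sigma_{18}(r)-\frac85\Sigma_{18}(p),\\[2pt]
 I_3=\Sigma_{19}(r)-19I_2,&I_4=2\Sigma_{20}(r)+\Sigma_{20}(p)-40I_3-380I_2 .
\end{array}
\]
Numerically, this gives $I_1=-1282$, $\,I_3=1048-29I_2$ and $I_4=-7416+780I_2$. From (\ref{eq:three}) we get
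\[
 J_1=\tfrac{11}{3}I_2-\tfrac{524}{9},\qquad J_2=7I_2-\tfrac{190}{3},\qquad J_3=2376-96I_2 .
\]
We substitute into (\ref{eq:first}) and (\ref{eq:second}). The number $I_2$ cancels in both, and we find
\[
 a-10b_0\,=\,-475\qquad\text{and}\qquad12b_0-a\,=\,739 .
\]
Hence $a=845$ and $b_0=132$. By Theorem~\ref{thm:transversal}, this is the class of the effective divisor $\overline\cD$ on $\fM$.
\end{proof}

\begin{remark}\label{rem:ten}
The calculation in Sections~\ref{sec5} and~\ref{sec6} can be repeated for seven sections in genus $10$.
It gives $a-10b_0=-3$ and $12b_0-a=5$. So it returns $7\lambda-\delta_0$, the class in \cite{FP} of the divisor $\mathcal{K}$
of linear sections of the $G_2$-Grassmannian.
\end{remark}

\appendix
\section{Computation}\label{app}

\paragraph{Reproducing the table.}
By the Jacobi--Trudi formula,
\[
 U(\epsilon,m)=\det\bigl(h_{11-2k+l}\bigr)_{1\leq k,l\leq10},\qquad\text{where}\quad
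 \sum_nh_nz^n=(1-z)^{-m}\exp\frac{\epsilon z}{1-z}.
\]
We have $U(-\epsilon,-m)=-U(\epsilon,m)$. In view of (\ref{eq:thresholds}), Table~\ref{tab} needs only the numbers
$U_i(m)=(\partial_\epsilon^iU)(0,m)$ with $m\geq8$ and $i+m\leq20$. For instance,
\[
 p_i\,=\,2^{i-46}\sum_{l=0}^{19-i}(-1)^l\binom{19-i}{l}\,U_i(19-i-2l).
\]
Sample values are $U_0(10)=2^{45}$, $U_9(8)=-2^{36}$ and $U_{10}(9)=2^{45}$. The last one gives $p_{10}=1024$.

\paragraph{Method.}
The table was computed by hand in exact arithmetic, without a computer. Instead of expanding the determinant, we used that
$U$ is an Umemura polynomial for Painlev\'e~V \cite{NY}. The function $\varsigma=\epsilon\,\partial_\epsilon\log U$ solves
\[
 \epsilon^2\varsigma'''+\epsilon\varsigma''+6\epsilon(\varsigma')^2-4\varsigma\varsigma'+(\epsilon^2-m^2)\varsigma'+2\epsilon(\varsigma-55)+55m\,=\,0,
\]
with derivatives in $\epsilon$. We evaluated the series solution of this equation, starting from the hook-content formula for $U(0,m)$.
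This was only a shortcut, as the entries are defined by the determinant above.

\paragraph{Checks.}
Since $Y^{19}=O(u^{38})$, we have $[Y^{19}u^{-37}]=[Y^{19}\cosh W\,u^{-37}]=0$. These identities say that
$\Sigma_{19}(p)=\Sigma_{19}(q)=0$. They were not used in computing Table~\ref{tab}, and together they involve every nonzero $U_i(m)$ that enters it.
Both hold exactly. The terms with even $i$ and the terms with odd $i$ each add up, in absolute value, to
$10298247820497186816$ for $p$, and to $164368055348206063616$ for $q$.
Remark~\ref{rem:ten} checks the formulas themselves against a known class.

\end{document}
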